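\documentclass[a4paper,10pt,leqno]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbf A}
\newcommand{\R}{\mathbb R}
\newcommand{\WW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\vark}{\varkappa}
\newcommand{\g}{\gamma}
\newcommand{\n}{\nabla}
\renewcommand{\d}{\delta}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}

\begin{document}

\title{Two-sided potential estimates for quasi-linear parabolic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We bound solutions of parabolic equations of $p$-Laplace type, with measurable coefficients and a space-time Radon measure as data, from above and from below by one nonlinear potential. The estimates hold for all $p>\frac{2n}{n+1}$, $p\ne2$. For $1<p\le\frac{2n}{n+1}$ we show that no potential gives such estimates.
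\end{abstract}

\section{Introduction and main results}

A theorem of Kilpel\"ainen and Mal\'y \cite{KM} bounds a non-negative solution of $-\Delta_pu=\nu$ from below by the Wolff potential
\[
W_p^\nu(y,R)=\int_0^R\left(\frac{\nu(B_r(y))}{r^{n-p}}\right)^{\frac1{p-1}}\frac{dr}r,
\]
and from above by the same potential plus a local term. We prove a parabolic counterpart of both bounds and determine the range of $p$ in which one exists.

Parabolic upper bounds are known in several cases. For $p=2$ see Duzaar and Mingione \cite{DM}. For measures independent of time, the bound by $W_p^\nu$ is due to Liskevich, Skrypnik and Sobol \cite{LSS1} if $p>2$, and to Liskevich and Skrypnik \cite{LS} if $\frac{2n}{n+1}<p<2$. For $p>2$ and time-dependent measures, \cite{LSS2} gives an upper bound by a potential $P_p^\mu$, recalled in \eqref{P} below. That potential cannot be a lower bound, because it is positive outside the support of the Barenblatt solution.

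The work closest to ours is the recent Wiener criterion of Avelin and Parviainen \cite{AP}. They estimate capacitary potentials of the model equation from both sides, using the comparison principle. Our potential has the form of their Wiener series, with the measure in place of the capacity. Here the measure and the solution are arbitrary, and no comparison principle is available.

Let $\Omega\subset\R^n\times\R$ be open, $n\ge1$, and let $\mu=\mu_+-\mu_-$ be a Radon measure on $\Omega$. We study the equation
\begin{equation}\label{eq}
u_t-\Div\A(x,t,u,\n u)=\mu\quad\text{in }\Omega,
\end{equation}
where $\A$ is a Carath\'eodory function such that, with constants $c_1,c_2>0$,
\begin{equation}\label{str}
\A(x,t,u,\xi)\cdot\xi\ge c_1|\xi|^p,\qquad|\A(x,t,u,\xi)|\le c_2|\xi|^{p-1}.
\end{equation}
Monotonicity of $\A$ is not assumed.

Our notion of solution allows infinite energy. Suppose that $u\in L^\infty_{loc}(L^1_{loc})$, that the truncations $\max\{-k,\min\{u,k\}\}$ belong to $L^p_{loc}(W^{1,p}_{loc})$, and that the gradient defined by them satisfies $|\n u|^{p-1}\in L^1_{loc}$. Put $F=\A(x,t,u,\n u)$. We call $u$ a \emph{solution} if \eqref{eq} and
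\begin{equation}\label{ent}
\partial_t\Phi(u)-\Div\big(\Phi'(u)F\big)+\Phi''(u)F\cdot\n u\le\mu_+
\end{equation}
hold in the sense of distributions, for all convex $\Phi\in C^2(\R)$ with $0\le\Phi'\le1$ and $\Phi''$ compactly supported.

For distributional solutions in $L^\infty_{loc}(L^1_{loc})\cap L^p_{loc}(W^{1,p}_{loc})$ inequality \eqref{ent} is automatic: mollify the equation in $(x,t)$, multiply by $\Phi'$ of the mollified solution, and pass to the limit. So the weak solutions of \cite{LSS1,LSS2,LS} are included. By Fatou's lemma \eqref{ent} also survives the usual approximation of the measure \cite{BDGO}, which covers, for example, the Barenblatt solution.

We now define the potential. Let $p\ne2$, $\beta=p+n(p-2)>0$ and $\mu\ge0$. Given $(y,s)$ and $R,T>0$, set
\[
\tau_j=2^{-j}T,\qquad I_j=[s-2\tau_j,\,s-\tau_j),\qquad h_j(\rho)=\left(\frac{\rho^p}{\tau_j}\right)^{\frac1{p-2}}.
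\]
Thus $\d=h_j(\rho)$ is the height for which $\tau_j=\d^{2-p}\rho^p$. With $\sup\emptyset=0$, define
\begin{equation}\label{W}
\WW^\mu(y,s;R,T)=\sum_{j=1}^\infty d_j,\qquad
d_j=\sup\big\{h_j(\rho):\ 0<\rho\le R,\ \ \mu(B_\rho(y)\times I_j)\ge h_j(\rho)\rho^n\big\}.
\end{equation}
We write $\WW^\mu(y,s)$ for the same sum with $R=\infty$, $\tau_j=2^{-j}$ and $j$ running over $\mathbb Z$. We also put
\[
u_*(y,s)=\lim_{r\to0}\ \essinf_{B_r(y)\times(s-r,s)}u .
\]
The numbers $n,p,c_1,c_2$ are called the data, and $\g$ denotes various positive constants determined by them.

\begin{theorem}\label{main}
Let $p>\frac{2n}{n+1}$, $p\ne2$, and let $u$ be a solution of \eqref{eq}. For almost every $(y,s)\in\Omega$ and every cylinder $Q=B_R(y)\times(s-T,s)\subset\Omega$ the following hold.
\begin{enumerate}
\item[(i)] With $M=\esssup_{s-T<t<s}\int_{B_R(y)}u_+\,dx$,
\[
u(y,s)\le\g\left\{\left(\frac{R^p}T\right)^{\frac1{p-2}}+\frac M{R^n}+\left(\frac{M^p}{T^n}\right)^{\frac1\beta}+\WW^{\g\mu_+}(y,s;R,T)\right\}.
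\]
\item[(ii)] If $\mu\ge0$ and $u\ge0$ in $Q$, then
\[
u(y,s)\ge\essinf_Qu+\g^{-1}\,\WW^{\mu/\g}\big(y,s;\tfrac R{16},\tfrac T2\big).
\]
\end{enumerate}
With $u_*(y,s)$ on the left, both estimates hold at every point.
\end{theorem}

In the whole space the local terms disappear.

\begin{corollary}\label{glob}
Let $p>\frac{2n}{n+1}$, $p\ne2$, $\mu\ge0$, and let $u\ge0$ be a solution in $\R^n\times(-\infty,T_0)$ such that
\begin{equation}\label{decay}
\lim_{R\to\infty}R^{-n}\esssup_{t<T_0}\int_{B_R}u\,dx=0.
\end{equation}
Then almost everywhere, and everywhere for $u_*$,
\begin{equation}\label{two}
\g^{-1}\WW^{\mu/\g}(y,s)\le u(y,s)\le\g\,\WW^{\g\mu}(y,s).
\end{equation}
If $p<2$, both potentials may be replaced by $\WW^\mu(y,s)$. If $\mu=\nu\otimes dt$, both may be replaced by $W^\nu_p(y,\infty)$.
\end{corollary}

The Cauchy problem fits this setting: extend $u$ by zero to $t<0$, so that the initial datum becomes the part of $\mu$ at $t=0$.

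For a mass $m$ at the origin and $s>0$, only the term with $\tau=\tau_j\in[s/2,s)$ can be non-zero. If $p>2$, it equals $(m^p/\tau^n)^{1/\beta}$ for $|y|^\beta<\tau m^{p-2}$ and vanishes elsewhere. If $p<2$, it equals $\min\{(m^p/\tau^n)^{1/\beta},(\tau/|y|^p)^{1/(2-p)}\}$. These are the shapes of the Barenblatt solutions. For $p>2$ the constants multiplying $\mu$ in \eqref{two} cannot be dropped, since the support of the solution depends on the coefficients.

The value $p=2$ is excluded, and our constants are not uniform as $p\to2$. In that case the role of \eqref{two} is played by Aronson's Gaussian bounds \cite{Ar}. The other restriction on $p$ cannot be removed, whichever potential is used.

\begin{theorem}\label{sharp}
Let $1<p\le\frac{2n}{n+1}$, $\eps\in(0,1)$ and $H>0$. There exist a measure $\nu\ge0$ supported in $B_{1/2}$, a smooth function $a$ with $|a-1|\le\eps$, and bounded positive Lipschitz functions $U(x)$, $u(x,t)$ satisfying \eqref{decay}, such that
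\[
-\Delta_pU=\nu\ \text{ in }\R^n,\qquad u_t-\Div\big(a(x,t)|\n u|^{p-2}\n u\big)=\nu\otimes dt\ \text{ in }\R^{n+1},
\]
and $u=U$ for large $|t|$, while for $|y|=1$
\[
U(y)=1,\qquad u(y,0)=H,\qquad \g(n,p)^{-1}\le W^\nu_p(y,\infty)\le\g(n,p).
\]
\end{theorem}

Indeed, suppose that \eqref{two} held for such $p$ with some functional of $\mu$ in place of $\WW$. The upper bound for $u$ and the lower bound for $\g^{2/(p-1)}U$ would give $H\le\g^{2+2/(p-1)}$, although $H$ is arbitrary.

The theorem also shows that each of the two Wolff bounds in Corollary~\ref{glob} fails in this range. In this global form, it answers negatively the suggestion in \cite{LS} that the upper bound might extend to $p>\frac{2n}{n+2}$. The example needs a variable coefficient. We do not decide whether some finer potential works for the model equation alone when $p\le\frac{2n}{n+1}$.

Finally we compare with the earlier upper bounds. Up to a constant factor, the potential of \cite{LSS2} is
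\begin{equation}\label{P}
P_p^\mu(y,s;R)=\sum_{i=0}^\infty D(2^{-i}R),\qquad
D(r)=\inf_{\d>0}\Big\{\d+r^{-n}\mu\big(B_r(y)\times(s-\d^{2-p}r^p,s+\d^{2-p}r^p)\big)\Big\}.
\end{equation}

\begin{proposition}\label{comp}
Let $p>\frac{2n}{n+1}$, $p\ne2$.
\begin{enumerate}
\item[(a)] If $\mu=\nu\otimes dt\ge0$, then $\WW^\mu(y,s;R,T)\le\g W^\nu_p(y,2R)$, and $\WW^\mu(y,s)$ is comparable to $W_p^\nu(y,\infty)$.
\item[(b)] If $p>2$ and $\mu\ge0$, then $\WW^\mu(y,s;R,T)\le\g P^\mu_p(y,s;R)$.
\item[(c)] If $p>2$ and $\lambda\in(0,1]$, then Theorem~\ref{main}(i) implies
\[
u(y,s)\le\g(\lambda)\left\{\left(\frac{R^p}T\right)^{\frac1{p-2}}+\left(\frac1{R^{n+p}}\iint_Qu_+^{(1+\lambda)(p-1)}dx\,dt\right)^{\frac1{1+\lambda(p-1)}}+P_p^{\mu_+}(y,s;R)\right\}.
\]
\end{enumerate}
\end{proposition}

Part (c) is the estimate of \cite{LSS2}. For $T=R^p$ and $\mu=\nu\otimes dt$ it is the estimate of \cite{LSS1}.

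The upper bound is proved by raising levels as in \cite{KM}, but the iteration runs over time intervals instead of radii and uses only $L^1$ norms. For $p>2$ we control the mass of all larger balls at once, an idea taken from DiBenedetto and Herrero \cite{DH}. The lower bound has the same outline as the sufficiency proof in \cite{AP}: mass gives positivity, and the gains add up along nested cylinders. Lemma~\ref{mass} replaces the comparison principle. We also use the expansion of positivity of DiBenedetto, Gianazza and Vespri \cite[Chap.~4]{DGV} (see also Kuusi \cite{Ku}), and include its proof because our solutions may jump in time.

Section~\ref{aux} collects integral estimates. Sections~\ref{up} and~\ref{low} prove Theorem~\ref{main}, and the last two sections prove the other statements.

\section{Auxiliary integral estimates}\label{aux}

Until Section~\ref{ex} we assume $p>\frac{2n}{n+1}$, $p\ne2$.

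We call $v$ a \emph{subsolution with measure} $\mu\ge0$ if it has the regularity required of solutions and satisfies \eqref{ent} with some field $F$ such that $F\cdot\n v\ge c_1|\n v|^p$ and $|F|\le c_2|\n v|^{p-1}$. We call $v$ a \emph{supersolution} if $-v$ is a subsolution with measure $0$. Subtracting \eqref{ent} from \eqref{eq} shows that a solution with $\mu\ge0$ is a supersolution. By mollification, so is any locally bounded $v\in L^p_{loc}(W^{1,p}_{loc})$ with $v_t\ge\Div F$ for such a field $F$.

Since $F=0$ a.e.\ on each level set, approximation and Fatou's lemma extend \eqref{ent} to all convex piecewise $C^2$ functions with $0\le\Phi'\le1$, where $\Phi''$ is the pointwise derivative. Hence $(v-l)_+$ is a subsolution with the same measure as $v$, and $\min\{v,k\}$ is a supersolution if $v$ is.

A \emph{cut-off} in a ball $B$ is a function $\zeta\in C_0^\infty(B)$ with $0\le\zeta\le1$. By \eqref{ent}, the function $t\mapsto\int\Phi(v)\zeta\,dx$ is locally of bounded variation, and \emph{we always take its left-continuous version}. This version equals the actual integral at each Lebesgue point of $t\mapsto v(t)\in L^1_{loc}$; we call these points Lebesgue times. For a subsolution and all $t_1<t_2$,
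\begin{equation}\label{basic}
\int\Phi(v)\zeta\,dx\Big|_{t_1}^{t_2}+c_1\int_{t_1}^{t_2}\!\!\int\Phi''(v)|\n v|^p\zeta\le c_2\int_{t_1}^{t_2}\!\!\int\Phi'(v)|\n v|^{p-1}|\n\zeta|+\mu\big(B\times[t_1,t_2)\big).
\end{equation}
The same holds with $\zeta$ replaced by $\zeta^N$, $N\ge1$.

By \emph{passing to the units $(\rho,\d)$} we mean replacing $v$ by $\d^{-1}v(\rho x,\d^{2-p}\rho^pt)$. This preserves $c_1,c_2$. Masses and values of $\mu$ are then measured in units of $\d\rho^n$.

For $\alpha\in(0,1]$ and $z\ge0$ set
\[
q_0=(1+\alpha)(p-1),\qquad\Phi_\alpha(z)=\int_0^z\big(1-(1+t)^{-\alpha}\big)dt,\qquad\Psi_\alpha(z)=2z-\Phi_\alpha(z).
\]
Then $z/2-\g(\alpha)\le\Phi_\alpha(z)\le z\le\Psi_\alpha(z)\le2z$.

\begin{lemma}\label{energy}
Let $v\ge0$, $V=1+v$, $N\ge p$, and let $\zeta$ be a cut-off in $B$. Put
\[
\mathcal E=\int_{t_1}^{t_2}\!\!\int V^{-1-\alpha}|\n v|^p\zeta^N,\qquad\mathcal R=\int_{t_1}^{t_2}\!\!\int V^{q_0}\zeta^{N-p}|\n\zeta|^p .
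\]
If $v$ is a subsolution with measure $\mu$, respectively a supersolution, then $\mathcal E<\infty$ and
\begin{align}
\int\Phi_\alpha(v)\zeta^Ndx\Big|_{t_1}^{t_2}+\g^{-1}\mathcal E&\le\g\mathcal R+\mu\big(B\times[t_1,t_2)\big),\label{sub}\\
-\int\Psi_\alpha(v)\zeta^Ndx\Big|_{t_1}^{t_2}+\g^{-1}\mathcal E&\le\g\mathcal R,\label{super}
\end{align}
respectively. Here $\g$ depends also on $\alpha$ and $N$.
\end{lemma}

\begin{proof}
Apply \eqref{basic} to $v$ with $\Phi_\alpha$, respectively to $-v$ with $-\frac12\Psi_\alpha(-z)$. The right hand side is finite, so $\mathcal E<\infty$. It remains to use Young's inequality in the form
\[
|\n v|^{p-1}\zeta^{N-1}|\n\zeta|\le\eta V^{-1-\alpha}|\n v|^p\zeta^N+\g(\eta)V^{q_0}\zeta^{N-p}|\n\zeta|^p.\qedhere
\]
\end{proof}

Now fix $\alpha<\min\{1,\beta\}/n$, so small that $q_0<1$ in the case $p<2$. Set
\[
q=p-1+\frac pn-\alpha,\qquad\sigma=\frac1p\Big(1-\frac{q_0}q\Big).
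\]
Then $q>\max\{1,q_0\}$ and $0<\sigma<1$. Fix $N$ so large that $(N-p)q\ge Nq_0$, $(N-1)q\ge N(q-\frac1n)$ and, if $p<2$, $N-p\ge Nq_0$. The last condition gives
\begin{equation}\label{sublin}
V^{q_0}\zeta^{N-p}\le1+V\zeta^N\qquad(p<2).
\end{equation}

\begin{lemma}\label{high}
Let $S\ge1$, $0<r\le1$, $0<\varrho\le S$, and let $I$ be an interval with $|I|\le S$. Let $v\ge0$ be a supersolution in $B_{\varrho+r}\times I$, or a subsolution there with $\mu(B_{\varrho+r}\times I)\le S$. Assume that $\esssup_I\int_{B_{\varrho+r}}v\,dx\le S$. Then
\begin{equation}\label{hi}
\iint_{B_\varrho\times I}v^q\le\g_Sr^{-C},\qquad\iint_{B_\varrho\times I}|\n v|^{p-1}\le\g_Sr^{-C}|I|^\sigma,
\end{equation}
where $C=C(n,p)$ and $\g_S$ depends on the data and $S$.
\end{lemma}

\begin{proof}
It suffices to integrate over compact subintervals of the interior of $I$. Take a cut-off $\zeta$ in $B_{\varrho+r}$ equal to $1$ on $B_\varrho$, with $|\n\zeta|\le2/r$. Put $V_k=\min\{V,k\}$ and $g=V_k^{q-1/n}\zeta^N$. For a.e.\ $t$, the H\"older and Sobolev inequalities give
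\[
\int V_k^q\zeta^Ndx\le\|g\|_{\frac n{n-1}}\Big(\int_{B_{\varrho+r}}V\,dx\Big)^{\frac1n}\le\g_S\int|\n g|\,dx .
\]
Let $X_k=\iint V_k^q\zeta^N$. Since $q-\frac1n-1+\frac{1+\alpha}p=q\frac{p-1}p$, we obtain
\[
X_k\le\g_S\,\mathcal E^{\frac1p}X_k^{\frac{p-1}p}+\g_Sr^{-1}\iint V_k^{q-\frac1n}\zeta^{N-1}.
\]
By Young's inequality and the choice of $N$, we get $X_k\le\g_S(\mathcal E+r^{-C})$. So $X=\iint V^q\zeta^N$ is finite and obeys the same bound.

Lemma~\ref{energy} and Young's inequality give $\mathcal E\le\g_S+\g\mathcal R\le\eta X+\g_S(\eta)r^{-C}$ for every $\eta>0$. Hence $X+\mathcal E\le\g_Sr^{-C}$. Finally, by H\"older's inequality,
\[
\iint_{B_\varrho\times I}|\n v|^{p-1}\le\mathcal E^{\frac{p-1}p}\Big(\iint_{B_\varrho\times I}V^{q_0}\Big)^{\frac1p}\le\mathcal E^{\frac{p-1}p}X^{\frac{q_0}{pq}}|B_\varrho\times I|^\sigma.\qedhere
\]
\end{proof}

We record some consequences, under the hypotheses of Lemma~\ref{high} and with $C$ increased by $1$. Let $\zeta$ be a cut-off in $B_\varrho$ with $|\n\zeta|\le2/r$, and let $t_1<t_2$ lie in $\bar I$. We use \eqref{basic}, and \eqref{hi} on $(t_1,t_2)$. For subsolutions and $k\ge0$, and for supersolutions, respectively, this gives
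\begin{align}
\int(v-k)_+\zeta\,dx\Big|_{t_1}^{t_2}&\le\mu\big(B_\varrho\times[t_1,t_2)\big)+\g_Sr^{-C}(t_2-t_1)^\sigma,\label{in}\\
\int v\zeta\,dx\Big|_{t_1}^{t_2}&\ge-\g_Sr^{-C}(t_2-t_1)^\sigma.\label{out}
\end{align}
For $k>0$ we have $(v-k)_+\le k^{1-q}v^q$. So each subinterval of $I$ of length $\eta$ contains a set of times of positive measure at which
\begin{equation}\label{good}
\int_{B_\varrho}(v-k)_+dx\le\g_Sr^{-C}\eta^{-1}k^{1-q}.
\end{equation}
Let $t_2$ be the right end of $I$ and $0<\eta\le|I|$. Starting \eqref{in} from such a time in $(t_2-\eta,t_2)$, we get for subsolutions
\begin{equation}\label{smooth}
\int(v-k)_+\zeta\,dx\Big|_{t=t_2}\le\mu(B_\varrho\times I)+\g_Sr^{-C}\big(\eta^\sigma+\eta^{-1}k^{1-q}\big).
\end{equation}
The last term can be made arbitrarily small by choosing first $\eta$ and then $k$.

\section{Proof of Theorem~\ref{main}(i)}\label{up}

We prove the estimate for any subsolution $u$ with measure $\mu\ge0$. Let $(y,s)=(0,0)$ and $M<\infty$. Write $t_j=-2\tau_j$, so that $I_j=[t_j,t_{j+1})$, and
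\[
m_j(\rho)=h_j(\rho)\rho^n=(\rho^\beta/\tau_j)^{\frac1{p-2}}.
\]
Let $\eps\in(0,1]$, and let $d_j$ be the terms of \eqref{W} for the measure $\eps^{-2}\mu$. We may assume that their sum is finite. By definition,
\begin{equation}\label{fail}
\mu(B_\rho\times I_j)\le\eps^2m_j(\rho)\qquad\text{if }\rho\le R\text{ and }h_j(\rho)>d_j.
\end{equation}
Given $k>0$, $j_0\ge2$ and $\d_{j_0-1}>0$, set $l_{j_0}=0$. For $j\ge j_0$ define $\d_j$, $\rho_j$ and $l_{j+1}$ by
\begin{equation}\label{seq}
\d_j=\tfrac12\d_{j-1}+d_j,\qquad h_j(\rho_j)=\d_j,\qquad l_{j+1}=l_j+k\d_j .
\end{equation}
Note that $\d_j>d_j$. Put $\vartheta=2^{-(p-1)/p}\in(\frac12,1)$. Since $\rho_j^p=\tau_j\d_j^{p-2}$ and $\d_{j+1}\ge\d_j/2$, we have
\begin{equation}\label{rad}
\rho_{j+1}\ge\vartheta\rho_j\ \text{ if }p>2,\qquad\rho_{j+1}\le\vartheta\rho_j\ \text{ if }p<2.
\end{equation}

\begin{lemma}\label{key}
One can choose $\eps$ and $k$ depending only on the data, an index $j_0$, and
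\[
0<\d_{j_0-1}\le\g\big\{(R^p/T)^{\frac1{p-2}}+MR^{-n}+(M^p/T^n)^{\frac1\beta}\big\},
\]
so that for all $j\ge j_0$ with $\rho_j\le R/2$
\begin{equation}\label{avg}
\esssup_{I_j}\int_{B_{\rho_j/2}}(u-l_j)_+dx\le\g\d_j\rho_j^n .
\end{equation}
\end{lemma}

\begin{proof}
\emph{The case $p>2$.} Fix a radially non-increasing cut-off $\zeta$ in $B_{3/4}$, equal to $1$ on $B_{1/2}$, with $|\n\zeta|\le8$. Put
\[
E_j(\rho,t)=\int(u-l_j)_+\zeta(x/\rho)\,dx .
\]
Let $j_0\ge2$ be the least index with $M\le\eps m_{j_0}(R/4)$, and let $\d_{j_0-1}=2h_{j_0}(R)$. By minimality, $\d_{j_0-1}\le\g(\eps)\{(R^p/T)^{1/(p-2)}+MR^{-n}\}$. We prove by induction on $j$ that
\begin{equation}\label{inv}
E_j(\rho,t_j)\le\eps m_j(\rho)\qquad\text{for }\rho_j\le\rho\le R.
\end{equation}
For $\rho\ge R/4$ this follows from $E_j\le M$. In particular it holds for $j=j_0$, because $\rho_{j_0}\ge R$.

Assume \eqref{inv} for some $j$. We claim that
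\begin{equation}\label{claim}
E_j(\rho,t)\le\eps m_{j+1}(\rho)\qquad\text{for }\rho_j\le\rho\le R,\quad t_j\le t\le t_{j+1}.
\end{equation}
This too is clear for $\rho\ge R/4$. So it suffices to deduce it for $\rho\in[\rho_j,R/2]$ from its validity for $2\rho$.

Pass to the units $(\rho,\eps h_j(\rho))$. The unit of mass is then $\eps m_j(\rho)$, and $I_j$ has length $\eps^{p-2}$. By \eqref{claim} for $2\rho$, the mass of $v=(u-l_j)_+$ in $B_1$ is at most $S=2^{(\beta+1)/(p-2)}$ during $I_j$. By \eqref{fail}, $\mu(B_1\times I_j)\le\eps$. Thus Lemma~\ref{high} applies with $\varrho=\frac34$, $r=\frac14$. From \eqref{in} and \eqref{inv} we get
\[
\int v\zeta\,dx\le1+\eps+\g\eps^{\sigma(p-2)}\le2^{\frac1{p-2}}\qquad\text{on }\bar I_j,
\]
if $\eps$ is small. Since $m_{j+1}=2^{1/(p-2)}m_j$, this is \eqref{claim}. Taking $\rho=\rho_j$ gives \eqref{avg}.

As $l_{j+1}\ge l_j$, \eqref{claim} also gives \eqref{inv} for $j+1$ and $\rho\ge\rho_j$. By \eqref{rad}, it remains to treat $\rho_j/2\le\rho<\rho_j$, and we may assume $\rho_j\le R/2$. Apply \eqref{smooth} in the units $(\rho_j,\eps\d_j)$. If $k=k(\eps)$ is large, it yields
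\[
E_{j+1}(\rho,t_{j+1})\le E_{j+1}(\rho_j,t_{j+1})\le2\eps\cdot\eps m_j(\rho_j).
\]
When $2\eps\le2^{-\beta/(p-2)}$, the right hand side is at most $\eps m_{j+1}(\rho_j/2)\le\eps m_{j+1}(\rho)$. This completes the induction.

\emph{The case $p<2$.} Take $\eps=1$, $j_0=2$ and $\d_1=2h_2(R)+2(M^p/\tau_2^n)^{1/\beta}$. Put
\[
M_j=\d_j\rho_j^n=\tau_j^{n/p}\d_j^{\beta/p},\qquad K_0=2^{1+(n+\beta)/p}.
\]
Then $\rho_j\le R$ for all $j\ge2$, $M_2\ge M$, and $2M_j\le K_0M_{j+1}$. We prove by induction that
\begin{equation}\label{inv2}
\int(u-l_j)_+\zeta\,dx\Big|_{t=t_j}\le K_0M_j\qquad\text{for every cut-off $\zeta$ in }B_{\rho_j}.
\end{equation}
This is clear for $j=2$. Assume it for $j$, pass to the units $(\rho_j,\d_j)$, and let $v=(u-l_j)_+$. Now $|I_j|=1$ and, by \eqref{fail}, $\mu(B_1\times I_j)\le1$.

Let $r=(1-\vartheta)/3$, and fix a cut-off $\zeta$ in $B_1$ equal to $1$ on $B_{\vartheta+2r}$. By \eqref{sub} and \eqref{sublin}, the function $Y=1+\int\Phi_\alpha(v)\zeta^Ndx$ satisfies
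\[
Y(t)\le K_0+2+\g\int_{t_j}^tY\qquad\text{on }I_j.
\]
Gronwall's lemma gives $\esssup_{I_j}\int_{B_{\vartheta+2r}}v\,dx\le\g$, which implies \eqref{avg}.

Now apply \eqref{smooth} with $\varrho=\vartheta+r$ and a cut-off $\zeta_1$ equal to $1$ on $B_\vartheta$. For large $k$ we get $\int(v-k)_+\zeta_1dx\le2$ at $t=t_{j+1}$. Since $\rho_{j+1}\le\vartheta\rho_j$ and $2M_j\le K_0M_{j+1}$, this is \eqref{inv2} for $j+1$.
\end{proof}

Summing \eqref{seq}, we find
\[
l:=\lim_{j\to\infty}l_j=k\sum_{j\ge j_0}\d_j\le k\d_{j_0-1}+2k\sum_{j\ge j_0}d_j .
\]
So $l$ does not exceed the right hand side of (i), and $\d_j\to0$. Also $\rho_j\to0$. For $p>2$ this follows from $\rho_j^p=\tau_j\d_j^{p-2}$, and for $p<2$ from \eqref{rad}. By \eqref{avg}, the mean value of $(u-l)_+$ over $B_{\rho_j/2}\times I_j$ tends to zero. Hence $u_*(y,s)\le l$.

For the statement about $u$ we use the strong density theorem \cite[Chap.~IV, \S10]{Saks}: almost every point of a measurable set is a point of density with respect to boxes with sides parallel to the axes, of arbitrary shape. Apply it to the sets $\{u>c\}$ and $\{u<c\}$ with $c$ rational. The cylinder $B_{\rho_j/2}\times I_j$ fills a fixed fraction of the box $[-\rho_j,\rho_j]^n\times[t_j,0]$. Therefore
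\begin{equation}\label{ae}
u_*(y,s)\le u(y,s)\le l
\end{equation}
outside a null set which does not depend on $R$ and $T$. \qed

\section{Proof of Theorem~\ref{main}(ii)}\label{low}

In this section pointwise inequalities on sets are meant almost everywhere. The first lemma shows that the mass of a supersolution cannot stay at high levels.

\begin{lemma}\label{mass}
For each $\theta\in(0,1]$ there is $k_0\ge1$, depending on the data and $\theta$, with the following property. If $v\ge0$ is a supersolution in $B_2\times(t',t''+\theta)$, then
\[
\esssup_{(t',t''+\theta)}\int_{B_2}\min\{v,k_0\}\,dx\le1\quad\Longrightarrow\quad\esssup_{(t',t'')}\int_{B_1}v\,dx\le2 .
\]
\end{lemma}

\begin{proof}
Let $e=(q-1)/2$, and put $k_i=2^ik_0$, $\eta_i=k_i^{-e}$, $r_i=k_i^{-e\sigma/(2C)}$. Define $R_0=2$, $R_{i+1}=R_i-2r_i$, and $T_0=t''+\theta$, $T_{i+1}=T_i-\eta_i$. If $k_0$ is large, then $R_i\ge1$ and $T_i\ge t''$ for all $i$. Set
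\[
f_i=\esssup_{(t',T_i)}\int_{B_{R_i}}\min\{v,k_i\}\,dx .
\]
Suppose that $f_i\le2$. The supersolution $w=\min\{v,k_{i+1}\}$ satisfies $w\le2\min\{v,k_i\}$, so its mass in $B_{R_i}$ is at most $4$ for $t<T_i$.

Let $t\in(t',T_{i+1})$ be a Lebesgue time. Apply Lemma~\ref{high} to $w$ on $(t,t+\eta_i)$, with $S=4$, $r=r_i$ and $\varrho=R_i-r_i$. Choose a Lebesgue time $t^*$ in this interval at which \eqref{good} holds with $k=k_i$, and at which $\int_{B_{R_i}}\min\{v,k_i\}dx\le f_i$. Since $w=\min\{v,k_i\}+(w-k_i)_+$, inequality \eqref{out} gives
\[
\int_{B_{R_{i+1}}}w(t)\,dx\le\int_{B_\varrho}w(t^*)\,dx+\g r_i^{-C}\eta_i^\sigma\le f_i+\g r_i^{-C}\big(\eta_i^{-1}k_i^{1-q}+\eta_i^\sigma\big).
\]
Thus $f_{i+1}\le f_i+\g k_i^{-e\sigma/2}$. For large $k_0$ the increments sum to at most $1$. Since $f_0\le1$, we get $f_i\le2$ for all $i$, and the lemma follows by monotone convergence.
\end{proof}

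\begin{lemma}\label{dg}
There are $\ell,\vark_0,\vark_1>0$, depending on the data, such that the following hold for every supersolution $v\ge0$ and every $k>0$.
\begin{enumerate}
\item[(a)] Let $\varrho\in\{1,2\}$. If $v$ is defined in $B_{\varrho+1}\times(0,3\ell k^{2-p})$ and $|\{v<k\}|\le\vark_0k^{2-p}$ there, then $v\ge k/2$ in $B_\varrho\times(2\ell k^{2-p},3\ell k^{2-p})$.
\item[(b)] If $v$ is defined in $B_2\times(t',t'')$ and $v\ge k$ in $B_2\times(t',t_1)$ for some $t_1>t'$, then $v\ge k/2$ in $B_1\times(t_1,t_2)$, where $t_2=\min\{t'',t_1+\vark_1k^{2-p}\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By scaling we may take $k=1$.

(a) The function $z=(1-v)_+\le1$ is a subsolution with measure $0$. Use \eqref{basic} with $\Phi(z)=z^2/2$ and $\zeta^p$, apply Young's inequality, and average over $t_1\in(0,\ell)$. This gives
\[
\esssup_{(\ell,3\ell)}\int_{B_{\varrho+1/2}}z^2dx\le\g(1+\ell^{-1})\vark_0 .
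\]
Apply the estimate of Section~\ref{up} to $z$ in $B_{1/2}(y)\times(s-\ell,s)$, where $y\in B_\varrho$ and $2\ell<s<3\ell$. We obtain
\[
z(y,s)\le\g\big\{\ell^{-\frac1{p-2}}+M+(M^p/\ell^n)^{\frac1\beta}\big\},\qquad M^2\le\g(1+\ell^{-1})\vark_0.
\]
Choosing first $\ell$ and then $\vark_0$, we make the right hand side at most $\frac12$.

(b) Extend $\min\{v,1\}$ by $1$ to all times $t<t_1$. The extension is a supersolution. Apply (a) to it in $B_2\times(t_2-3\ell,t_2)$, with $\vark_1=\min\{\ell,\vark_0/|B_2|\}$.
\end{proof}

\begin{lemma}\label{pos}
For each $\alpha_0>0$ there are $b,\eps_0>0$, depending on the data and $\alpha_0$, with the following property. Let $w\ge0$ be a supersolution in $B_4\times J$, where $|J|=bh^{2-p}$, and assume that
\begin{equation}\label{fat}
\int_{B_3}\min\{w,h\}\,dx\ge\alpha_0h\qquad\text{for a.e. }t\in J.
\end{equation}
Then $w\ge\eps_0h$ in $B_2\times J'$ for some open interval $J'\subset J$.
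\end{lemma}

\begin{proof}
Let $h=1$ and $h_1=\alpha_0/(2|B_3|)$. By \eqref{fat}, $h_1\le\frac12$ and $|\{w(t)\ge h_1\}\cap B_3|\ge\alpha_0/2$ for a.e.\ $t$. Replace $w$ by $\min\{w,h_1\}$. For $0<k<h_1/2$ put $g=\log\frac{h_1+k}{w+k}$.

Apply \eqref{basic} to $-w$, with $\zeta^p$ and with $\Phi'(-z)=k^{p-1}(z+k)^{1-p}$ for $z\ge0$. After Young's inequality,
\[
\iint_{B_3\times J}|\n g|^p\le\g\Big(b+\int_0^1(z+k)^{1-p}dz\Big)\le\g b\qquad\text{if }b\ge1+k^{2-p}.
\]
For a.e.\ $t$ the function $g$ vanishes on a subset of $B_3$ of measure at least $\alpha_0/2$. Moreover $g\ge\log\frac{h_1}{2k}$ on $\{w<k\}$. By Poincar\'e's inequality,
\[
|\{w<k\}\cap(B_3\times J)|\le\g(\alpha_0)\,b\,\Big(\log\frac{h_1}{2k}\Big)^{-p}.
\]
Fix $k$ so small that the right hand side is at most $b\vark_0/(3\ell)$. Then fix $b\ge1+k^{2-p}$ to be an integer multiple of $3\ell k^{2-p}$, and split $J$ into intervals of length $3\ell k^{2-p}$. Lemma~\ref{dg}(a) applies on one of them, and the assertion follows with $\eps_0=k/2$.
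\end{proof}

The next lemma is the main step.

\begin{lemma}\label{step}
There are $K>1$ and $c\in(0,1)$, depending on the data, with the following property. Let $\tau=\d^{2-p}\rho^p$, and let $u\ge l$ be a solution in $B_{16\rho}\times(-3\tau,0)$ with $\mu\ge0$. If
\[
\mu\big(B_\rho\times[-2\tau,-\tau)\big)\ge K\d\rho^n,
\]
then $u\ge l+c\d$ in $B_\rho\times(-c\tau,0)$.
\end{lemma}

\begin{proof}
We may take $l=0$. Let $\tau_*$ be a constant depending on the data, to be fixed below, with $\tau_*\ge4$ if $p>2$. In the units $(4\rho,(4^p\tau_*)^{1/(p-2)}\d)$ we have $\rho=\frac14$ and $\tau=\tau_*$. So it suffices to show that $u\ge c$ in $B_1\times(-c,0)$ whenever $\mu(B_{1/4}\times[-2\tau_*,-\tau_*))$ is large enough.

Suppose that $\esssup_{(-2\tau_*,-\tau_*)}\int_{B_1}u\,dx\le2$. Take a cut-off $\zeta$ in $B_{1/2}$ equal to $1$ on $B_{1/4}$. The equation and Lemma~\ref{high} for supersolutions give
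\[
\mu\big(B_{1/4}\times[-2\tau_*,-\tau_*)\big)\le\int u\zeta\,dx\Big|_{-2\tau_*}^{-\tau_*}+\g\int_{-2\tau_*}^{-\tau_*}\!\int_{B_{1/2}}|\n u|^{p-1}\le\g(\tau_*).
\]
We choose $K$ so large that this is impossible. Then Lemma~\ref{mass}, with $\theta=\min\{1,\tau_*/4\}$, provides a Lebesgue time $t_0\in(-2\tau_*,-\frac34\tau_*)$ such that
\begin{equation}\label{start}
\int_{B_2}v(t_0)\,dx>1,\qquad\text{where }v=\min\{u,k_0\}.
\end{equation}

We shall use the following substitution from \cite{DGV}. Let $\phi(t)>0$ be smooth and increasing, let $w=\phi v$, and introduce a new time by $d\tilde t=\phi^{2-p}dt$. If $F$ is the field of $v$, then $w_{\tilde t}\ge\Div(\phi^{p-1}F)$. Hence $w$ is a supersolution with the same $c_1,c_2$. We shall also use the inequality $\min\{v,h\}\ge hv/k_0$ for $0<h\le k_0$.

\emph{The case $p>2$.} Here $\theta=1$, so $k_0$ does not depend on $\tau_*$. For $0<h\le1$ apply \eqref{out} to $\min\{v,h\}$ in the units $(1,h)$, with $\varrho=3$ and $r=1$. By \eqref{start}, there is $\eta\in(0,1)$ depending on the data such that
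\[
\int_{B_3}\min\{v(t),h\}\,dx\ge\frac h{2k_0}\qquad\text{at all Lebesgue times }t<0\text{ with }0<t-t_0\le\eta h^{2-p}.
\]
For $t>t_0+\eta$ take $h=(\eta/(t-t_0))^{1/(p-2)}$. Let $\phi=(t-t_0)^{1/(p-2)}$, so that $\tilde t=\log(t-t_0)$. For these times $w$ satisfies \eqref{fat} with $\alpha_0=1/(2k_0)$ and with $\eta^{1/(p-2)}$ in place of $h$.

Put $\Lambda=\eta e^{b/\eta}$ and fix $\tau_*=4\max\{1,\Lambda\}$. Apply Lemma~\ref{pos} on the interval $\eta<t-t_0<\Lambda$, which has length $b/\eta$ in the new time. We find an interval $(t',t_1)$ with $t_1\le-\tau_*/2$ such that
\[
v\ge\eps_0(\eta/\Lambda)^{\frac1{p-2}}\qquad\text{in }B_2\times(t',t_1).
\]
Fix $k>0$ below this bound and so small that $\vark_1k^{2-p}\ge2\tau_*$. Lemma~\ref{dg}(b) gives $v\ge k/2$ in $B_1\times(t_1,0)$.

\emph{The case $p<2$.} Fix a cut-off $\zeta$ in $B_3$ equal to $1$ on $B_2$, and let $Y=1+\int\Psi_\alpha(v)\zeta^Ndx$. By \eqref{super} and \eqref{sublin}, $Y'\ge-\g_1Y$ in the sense of distributions, where $\g_1$ does not depend on $k_0$. Fix $\tau_*$ by $e^{-2\g_1\tau_*}=\frac34$. Since $Y(t_0)>2$, we have $Y\ge\frac32$ on $(t_0,0)$. Hence $\int_{B_3}v\,dx\ge\frac14$ there.

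Let $\phi=|t|^{-1/(2-p)}$, so that $\tilde t=-\log|t|$. Take $b,\eps_0$ from Lemma~\ref{pos} with $\alpha_0=1/(4k_0)$, and define $h$ by $\vark_1(\eps_0h)^{2-p}=1$. Choose $\eta\le\tau_*/2$ such that $h\le k_0\eta^{-1/(2-p)}$. Then $w$ satisfies \eqref{fat} for $-\eta<t<0$.

Lemma~\ref{pos} gives an interval $(t',t_1)$ with $\eta\exp(-bh^{2-p})\le|t_1|\le\eta$ such that
\[
v\ge k:=\eps_0h|t_1|^{\frac1{2-p}}\qquad\text{in }B_2\times(t',t_1).
\]
Since $\vark_1k^{2-p}=|t_1|$, Lemma~\ref{dg}(b) gives $v\ge k/2$ in $B_1\times(t_1,0)$. Both $k$ and $|t_1|$ are bounded below in terms of the data.
\end{proof}

We now complete the proof of (ii). Let $(y,s)=(0,0)$, and consider the potential $\WW^{\mu/K}(0,0;\frac R{16},\frac T2)$ with its $\tau_j$, $I_j$, $h_j$. Take a finite set $\mathcal J$ of indices, and radii $\rho_j\le R/16$, such that
\[
\mu(B_{\rho_j}\times I_j)\ge K\d_j\rho_j^n,\qquad\d_j=h_j(\rho_j)\qquad(j\in\mathcal J).
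\]
The potential is the supremum of $\sum_{j\in\mathcal J}\d_j$ over all such choices.

Call two indices $i<j$ \emph{compatible} if $3\tau_j\le c\tau_i$ and $16\rho_j\le\rho_i$. If the first condition fails, then $j-i$ is bounded in terms of the data. If the second fails, then $(\d_j/\d_i)^{p-2}>16^{-p}2^{j-i}$. In either case
\begin{equation}\label{incomp}
\min\{\d_i,\d_j\}\le\g\,2^{-|i-j|/|p-2|}\max\{\d_i,\d_j\}.
\end{equation}
Select an index with the largest $\d_j$, discard the indices not compatible with it, and repeat with those that remain. This produces pairwise compatible indices $j_1<\dots<j_m$. By \eqref{incomp},
\[
\sum_{j\in\mathcal J}\d_j\le\g\sum_{i=1}^m\d_{j_i}.
\]
The cylinder $B_{16\rho_{j_1}}\times(-3\tau_{j_1},0)$ lies in $Q$. By compatibility, Lemma~\ref{step} can be applied to $j_1,\dots,j_m$ in turn, each time with the level reached at the previous step. Hence
\[
u\ge\essinf_Qu+c\sum_{i=1}^m\d_{j_i}\qquad\text{in }B_{\rho_{j_m}}\times(-c\tau_{j_m},0).
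\]
Taking the supremum over all choices proves (ii) for $u_*$. By the first inequality in \eqref{ae}, it holds for $u$ almost everywhere. \qed

\section{Proofs of Proposition~\ref{comp} and Corollary~\ref{glob}}

\begin{proof}[Proof of Proposition~\ref{comp}]
Let $r_i=2^{-i}R$. The numbers $h_j(r_i)$ form a geometric progression with ratio different from $1$, both in $i$ and in $j$. Moreover $h_j(\rho)$ is comparable to $h_j(r_i)$ for $\rho\in(r_{i+1},r_i]$.

Suppose that for some numbers $b_i$ the condition in \eqref{W}, with $\rho\in(r_{i+1},r_i]$, implies $h_j(\rho)\le\g b_i$. Then
\begin{equation}\label{sum}
\sum_jd_j\le\g\sum_i\ \sum_{j:\,h_j(r_i)\le\g b_i}h_j(r_i)\le\g\sum_ib_i .
\end{equation}

(a) Put $\omega(r)=(r^{p-n}\nu(B_r(y)))^{1/(p-1)}$. The condition in \eqref{W} reads $h_j(\rho)\le\omega(\rho)$. So \eqref{sum} holds with $b_i=\omega(r_i)$, and $\sum_i\omega(r_i)\le\g W_p^\nu(y,2R)$. For the untruncated potentials take $r_i=2^{-i}$ with $i\in\mathbb Z$. The same upper bound holds, and conversely
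\[
W_p^\nu(y,\infty)\le\g\sum_i\omega(r_i)\le\g\sum_{i,j:\,h_j(r_i)\le\omega(r_i)}h_j(r_i)\le\g\sum_jd_j .
\]

(b) Let $\rho\in(r_{i+1},r_i]$ satisfy the condition in \eqref{W}, and let $\d>0$. If $\d^{2-p}r_i^p\le2\tau_j$, then $\d\ge2^{-1/(p-2)}h_j(\rho)$. Otherwise the cylinder in \eqref{P} with $r=r_i$ contains $B_\rho(y)\times I_j$, so the second term in $D(r_i)$ is at least $2^{-n}h_j(\rho)$. Thus \eqref{sum} holds with $b_i=D(r_i)$.

(c) Let $\d$ be the sum of the first two terms in the braces and of $D(R)$, computed for $\mu_+$. Then $T'=\d^{2-p}R^p\le T$. In the units $(R,\d)$ the cylinder $B_R(y)\times(s-T',s)$ becomes $B_1\times(-1,0)$. There both $\mu_+$ and $u_+^{(1+\lambda)(p-1)}$ have mass at most $1$.

Use \eqref{sub} for $u_+$ with $\alpha=\lambda$, and average over $t_1\in(-1,-\frac12)$. As $(1+\lambda)(p-1)>1$, we get
\[
\esssup_{(-1/2,0)}\int_{B_{1/2}}u_+dx\le\g(\lambda).
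\]
Now apply Theorem~\ref{main}(i) in $B_{R/2}(y)\times(s-T'/2,s)$, and use (b) together with $P_p^{K\mu_+}\le KP_p^{\mu_+}$ for $K\ge1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{glob}]
The lower bound follows from Theorem~\ref{main}(ii) on letting $R\to\infty$ and $T=2^k\to\infty$.

For the upper bound fix $\d>0$, and define $R$ by $T=2^k=\d^{2-p}R^p$. The first three terms in Theorem~\ref{main}(i) equal
\[
\d,\qquad MR^{-n},\qquad(MR^{-n})^{p/\beta}\d^{1-p/\beta}.
\]
By \eqref{decay}, the last two tend to zero as $k\to\infty$. Then let $\d\to0$.

Let $p<2$ and $K\ge1$. If $\rho$ satisfies the condition in \eqref{W} for $K\mu$, then $\rho'=K^{(2-p)/\beta}\rho\ge\rho$ satisfies it for $\mu$, and $h_j(\rho')=K^{-p/\beta}h_j(\rho)$. Hence $\WW^{K\mu}\le K^{p/\beta}\WW^\mu$, which gives the second assertion. The last assertion follows from Proposition~\ref{comp}(a) and the homogeneity of $W_p^\nu$.
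\end{proof}

\section{Proof of Theorem~\ref{sharp}}\label{ex}

Here $n\ge2$, $p<2$, and the assumption on $p$ means that $\kappa=\frac{n-p}{p-1}\ge n$. Put
\[
z(r)=\int_1^r\varrho^{\,n-1-\kappa}d\varrho .
\]
Then $z(r)\to-\infty$ as $r\to0$, and
\begin{equation}\label{z}
rz'(r)=r^{n-\kappa}=1-(\kappa-n)z\le\g(1+|z|).
\end{equation}
The solution will be a slow modulation of $|x|^{-\kappa}$, described in the variables $(z,t)$.

Let $J$ be a large integer, so that $\theta=H^{1/J}\in[\frac12,2]$. Fix $\varphi\in C_0^\infty((-2,2)^2)$ equal to $1$ on $[-1,1]^2$. Define
\[
L_j=\theta^jz-\theta^{j(p-1)}t,\qquad\varphi_j=\varphi\big(4^{j-J}z,\,4^{j-J}\theta^{j(p-2)}t\big),\qquad G=L_0+\sum_{j=0}^{J-1}\varphi_j\,(L_{j+1}-L_j).
\]
Each $\varphi_j$ equals $1$ near $\supp\varphi_{j+1}$. Therefore $G=z-t$ outside $\supp\varphi_0$, and $G=L_J$ near the origin. In particular $G_z(0,0)=H$.

Given a point of $\supp\varphi_0$, let $j\le J-1$ be the largest index such that $\supp\varphi_j$ contains it. Let $(Z,S)$ be the arguments of $\varphi$ in the definition of $\varphi_j$. Near this point
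\[
G=4^{J-j}\theta^j\Big\{Z-S+\varphi(Z,S)\big((\theta-1)Z-(\theta^{p-1}-1)S\big)\Big\},
\]
and $1+|z|\le3\cdot4^{J-j}$. Consequently, with implied constants independent of $j$ and $J$,
\begin{equation}\label{G}
G_z=\theta^j\big(1+O(\theta-1)\big),\qquad-G_t=\theta^{j(p-1)}\big(1+O(\theta-1)\big),\qquad(1+|z|)\,G_{zz}=\theta^jO(\theta-1).
\end{equation}

Choose $r_0<\frac12$ with $z(2r_0)<-2\cdot4^J$. Let $U=\max\{|x|,r_0\}^{-\kappa}$. Since $(\kappa+1)(p-1)=n-1$, we have $-\Delta_pU=\nu$, where $\nu$ is the uniform measure on $\{|x|=r_0\}$ of total mass $\kappa^{p-1}|\partial B_1|$. The support and mass of $\nu$ give the stated bounds for $W_p^\nu(y,\infty)$ when $|y|=1$.

With $r=|x|$, and with the derivatives of $G$ evaluated at $(z(r),\kappa^{p-1}t)$, set
\[
u=G_z\,U,\qquad F=\kappa^{p-1}G_t\,r^{-n}x\ \text{ for }r>r_0,\qquad F=0\ \text{ for }r<r_0 .
\]
For $r<2r_0$, and also for large $|t|$, we have $u=U$ and $F=|\n U|^{p-2}\n U$. For $r>r_0$,
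\[
\Div F=\kappa^{p-1}r^{1-n}z'(r)\,G_{tz}=\kappa^{p-1}r^{-\kappa}G_{tz}=u_t .
\]
Hence $u_t-\Div F=\nu\otimes dt$ in $\R^{n+1}$.

Next, for $r>r_0$,
\[
u_r=-\kappa r^{-\kappa-1}\Gamma,\qquad\Gamma=G_z-\kappa^{-1}r^{n-\kappa}G_{zz}.
\]
By \eqref{z} and \eqref{G}, $\Gamma=\theta^j(1+O(\theta-1))$, which is positive for large $J$. Therefore
\[
F=a\,|\n u|^{p-2}\n u,\qquad a=\frac{-G_t}{\Gamma^{p-1}}=1+O(\theta-1).
\]
The function $a$ equals $1$ for $r_0<r<2r_0$, and we extend it by $1$ to $r\le r_0$. It is smooth, and $|a-1|\le\eps$ if $J$ is large.

Finally, $u$ is Lipschitz and $0<u\le\g\max\{1,H\}U$, so \eqref{decay} holds. For $|y|=1$ we have $U(y)=1$ and $u(y,0)=G_z(0,0)=H$. \qed

\end{document}
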